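\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\Dqc}{\mathrm D_{\mathrm{qc}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cEnd}{\operatorname{\mathcal{E}nd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\FM}{\operatorname{FM}}
\newcommand{\Fl}{\mathrm{Fl}}
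\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fo}{\mathfrak o}
\newcommand{\bo}{\boxtimes}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\title[Partners of moduli spaces of semistable bundles]{Fourier--Mukai partners of moduli spaces of semistable bundles in arbitrary rank and degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the projective schemes derived equivalent to the moduli space $U_C(r,d)$ of semistable bundles and describe its derived autoequivalence group. The results hold for every smooth complex projective curve $C$ of genus $g\geq2$, every rank $r\geq2$ and every degree $d$, so they include the singular moduli spaces. They were known for coprime $r,d$ on curves of genus at least three without automorphisms. We also show that the derived category determines $C$, $r$ and $\pm d\bmod r$, except when $g=r=2$ and $d$ is even, where we give counterexamples.
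\end{abstract}
\maketitle

\section{Introduction}\label{secintro}

We work over $\C$. Varieties are integral, and functors between derived categories are exact and $\C$-linear. A \emph{Fourier--Mukai partner} of a projective variety $X$ is a projective scheme $W$ whose bounded derived category of coherent sheaves $\Db(W)$ is equivalent to $\Db(X)$. We do not assume that $W$ is smooth, irreducible or reduced. The set of isomorphism classes of partners is denoted by $\FM(X)$.

Fano varieties have no partners other than themselves \cite{BO,Ballard}, while the partners of an abelian variety are described by Orlov's isometries \cite{Orlov}. A moduli space of bundles on a curve is built from one variety of each kind. Fix a smooth projective curve $C$ of genus $g\geq2$, integers $r\geq2$ and $d$, and $L\in\Pic^d(C)$. Put
\[
 M=U_C(r,d),\quad N=SU_C(r,L),\quad J=\Pic^0(C),\quad H=J[r],\quad n=\gcd(r,d).
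\]
Thus $M$ is the moduli space of semistable bundles of rank $r$ and degree $d$, and $N\subset M$ is the locus with determinant $L$. The variety $N$ is Gorenstein and Fano \cite{DN}, and tensor product identifies $M$ with $(N\times J)/H$. We call $(g,r,d)$ \emph{exceptional} if $g=r=2$ and $d$ is even; then $N\simeq\PP^3$. In all other cases with $n>1$, both $M$ and $N$ are singular \cite{NR69}.

The closest earlier work is that of Zuo \cite{Zuo}, who classified the smooth partners and the autoequivalences of $M$ under three hypotheses: $n=1$, $g\geq3$ and $\Aut(C)=1$. He also proved a derived Torelli theorem for $n=1$ and $g\geq4$. His identification of a partner uses its smoothness, the terminality of $N/H$, and a splitting theorem for the Albanese morphism. We remove all of these hypotheses.

Write $\widehat A$ for the dual of an abelian variety $A$, and $\widehat u$ for the dual of a homomorphism $u$. An \emph{isometry} is an isomorphism
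\[
 \mat abce:A\times\widehat A\longrightarrow A'\times\widehat{A'}
 \qquad\text{with inverse}\qquad
 \mat{\widehat e}{-\widehat b}{-\widehat c}{\widehat a}.
\]
Given an isomorphism $\beta:J[r]\to A[r]$, let $X_{A,\beta}$ be the quotient of $N\times A$ by the free action $\eta\cdot(E,x)=(E\otimes\eta,x-\beta\eta)$ of $H$. Define a finite group
\begin{equation}\label{Gamma}
 \Gamma=\begin{cases}
 \operatorname{Sp}(J[2])&\text{if $(g,r,d)$ is exceptional},\\
 \Aut(C)\times\{\pm1\}&\text{if $r\geq3$ and $r\mid2d$},\\
 \Aut(C)&\text{otherwise}.
 \end{cases}
\end{equation}
It acts on $J[r]$, with $(\sigma,\epsilon)$ acting as $\epsilon\sigma_*$, and it preserves the Weil pairing.

\begin{theorem}\label{main}
For all $C$, $r$ and $d$ as above, a projective scheme is a Fourier--Mukai partner of $M$ if and only if it is isomorphic to a quotient $X_{A,\beta}$ admitting an isometry
\begin{equation}\label{criterion}
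 \mat abce:J\times\widehat J\longrightarrow A\times\widehat A
 \quad\text{with}\quad a|_{J[r]}=\beta,\quad c\in r^2\Hom(J,\widehat A).
\end{equation}
One has $X_{A,\beta}\simeq X_{A',\beta'}$ if and only if $u\beta=\beta's$ for some $s\in\Gamma$ and some isomorphism of abelian varieties $u:A\to A'$. The set $\FM(M)$ is finite.
\end{theorem}

Condition \eqref{criterion} is the one found in \cite[Theorem~1.1]{Zuo}. Since a sign can be absorbed in $u$, the number of partners does not depend on $d$ outside the exceptional case. When $\End(J)$ is a totally real maximal order, the answer is a familiar arithmetic group.

\begin{corollary}\label{rayclass}
Suppose that $(g,r,d)$ is not exceptional and that $\End(J)$ is the ring of integers $\fo$ of a totally real field. Then $\FM(M)$ is in bijection with the ray class group of modulus $r\fo$. In particular,
\[
 \#\FM(M)=\#\operatorname{Cl}(\fo)\cdot\bigl[(\fo/r\fo)^\times:\operatorname{im}\fo^\times\bigr].
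\]
\end{corollary}

For $\fo=\Z$ this group is $(\Z/r\Z)^\times/\{\pm1\}$, as in \cite[Corollary~1.2]{Zuo}.

To describe the autoequivalences, identify $\widehat J$ with $J$ by the principal polarization $\lambda$, and let $U(J\times\widehat J)$ be the group of self-isometries. Set
\begin{equation}\label{calU}
 \mathcal U=\left\{(m,s,v)\in\Z\times\Gamma\times U(J\times\widehat J):\
 v|_{J[r]\times J[r]}=\mat{s}{0}{\frac{mr}{n}s}{s}\right\}.
\end{equation}

\begin{theorem}\label{group}
For all $C$, $r$ and $d$ as above, there is an exact sequence
\begin{equation}\label{sequence}
 1\longrightarrow\Z\times J(\C)\times\widehat J(\C)\longrightarrow\Aut\Db(M)\longrightarrow\mathcal U\longrightarrow1.
\end{equation}
The factor $\Z$ consists of the shifts, and $(m,s,v)$ acts on $J(\C)\times\widehat J(\C)$ through $v$.
\end{theorem}

For $n=1$ and $\Gamma=1$, this is the exact sequence of \cite[Theorem~1.3]{Zuo}, with one factor $\Z$ moved to the quotient. Zuo splits his sequence when $\End(J)=\Z$ and leaves the general case open. We show that it does not split when $J$ has real multiplication by a field other than $\Q$, even over a subgroup of finite index (Proposition~\ref{nonsplit}).

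\begin{theorem}[Derived Torelli]\label{torelli}
Let $C'$ be a smooth projective curve of genus at least two, let $r'\geq2$, and let $d'\in\Z$. If $(g,r,d)$ is not exceptional, the following are equivalent:
\begin{enumerate}
\item $U_C(r,d)$ and $U_{C'}(r',d')$ are derived equivalent;
\item they are isomorphic;
\item $C\simeq C'$, $r=r'$ and $d'\equiv\pm d\pmod r$.
\end{enumerate}
In the exceptional case, both $(1)\Rightarrow(2)$ and $(2)\Rightarrow(3)$ fail for suitable curves.
\end{theorem}

The proofs have two main ingredients. The first describes every equivalence from a quotient $(B\times A)/H$, with $B$ a Gorenstein Fano variety and $A$ abelian, to an arbitrary projective scheme (Theorem~\ref{structure}). It needs no condition on the fixed loci of $H$ or on the singularities of $B/H$. As in Zuo's treatment of products, we use the Rouquier isomorphism \cite{Rouquier} and Orlov's theorem to remove the abelian part of an equivalence. The new point is that the character line bundles of the cover $B\times A$ correspond to line bundles on any partner. This lets us reconstruct the partner directly from its point objects.

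The second ingredient is the determination of all isomorphisms between fixed-determinant spaces (Theorem~\ref{standard}). Automorphisms were computed for $g\geq3$ by Kouvidakis and Pantev \cite{KP}; see also \cite{HR,BGM}. The curve and the rank are recovered for $g\geq2$ in \cite{ABGM}; see also \cite{GGL}. We need the isomorphisms themselves, in every genus. We obtain them by extending the method of Hwang and Ramanan \cite{HR}, who assume $g\geq4$.

Section~\ref{secgeometry} contains the geometry, and Section~\ref{secequiv} treats equivalences of general product quotients. Section~\ref{secpartners} proves Theorems~\ref{main} and~\ref{torelli} and Corollary~\ref{rayclass}. Section~\ref{secauto} proves Theorem~\ref{group} and discusses splitting.

\section{Geometry of the quotients and of the moduli spaces}\label{secgeometry}

We first record the properties of product quotients that we use. We then determine the isomorphisms between fixed-determinant moduli spaces.

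For a line bundle $R$ we write $M_R=(-\otimes R)$, and $k(v)$ is the skyscraper sheaf at a closed point $v$. On an abelian variety $A$, let $t_x$ be translation by $x$, let $P_\xi$ be the line bundle given by $\xi\in\widehat A$, and put $T_x=t_{x*}$ and $M_\xi=M_{P_\xi}$. A line bundle $D$ on $A$ defines $\phi_D:A\to\widehat A$, $x\mapsto t_x^*D\otimes D^{-1}$. The maps $\phi_D$ are exactly the symmetric homomorphisms.

We use two facts on algebraic groups \cite[Section~3.1]{Brion}. An abelian subvariety of a connected algebraic group is central, so there is a largest one. An abelian variety acting faithfully on a variety has finite stabilizers.

\subsection{Product quotients}\label{secquotients}

By a \emph{Fano variety} we mean a normal Gorenstein projective variety $B$ with $\omega_B^{-1}$ ample and $H^1(B,\cO_B)=0$. Let $H\subset\Aut(B)$ be a finite abelian subgroup. A \emph{marking} is an injective homomorphism $\beta:H\to A$ to a nonzero abelian variety. Put
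\[
 Y=B\times A,\qquad \eta\cdot(z,x)=(\eta z,x-\beta\eta),\qquad X=X_{A,\beta}=Y/H.
\]
Let $q:A\to A_0=A/\beta(H)$ be the quotient map and let $\Xi=\ker\widehat q$, a group of order $|H|$. There are natural maps
\[
 \pi:Y\longrightarrow X,\qquad\delta:X\longrightarrow A_0,\qquad p:X\longrightarrow Z=B/H.
\]
The map $\pi$ is finite \'etale, so $X$ is normal and Gorenstein. Translations give an action of $A$ on $X$ whose orbits are the fibres of $p$. This action is free over the image $Z^\circ\subset Z$ of the free locus of $H$ in $B$.

\begin{lemma}\label{quotient}
\begin{enumerate}
\item The map $\delta$ is an Albanese morphism, $\delta^*$ identifies $\widehat A_0$ with $\Pic^0(X)$, and $\pi_*\cO_Y=\bigoplus_{\xi\in\Xi}\delta^*P_\xi$. For $\xi\in\Xi$, the bundle $\delta^*P_\xi$ is trivial on a neighbourhood of each fibre of $p$ over $Z^\circ$.
\item For sufficiently divisible $k>0$, the system $|\omega_X^{-k}|$ defines the morphism $p$. The largest abelian subvariety of $\Aut^0(X)$ is $A$.
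\item Let $X'$ be defined by other data $(B',H',A',\beta')$. The isomorphisms $X\to X'$ are the maps $[z,x]\mapsto[f(z),u(x)+x_0]$, where $x_0\in A'$, $u:A\to A'$ is a group isomorphism, and $f:B\to B'$ is an isomorphism such that
\[
 fHf^{-1}=H',\qquad u\beta(\eta)=\beta'(f\eta f^{-1})\quad(\eta\in H).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The cover $\pi$ is the base change of $q$ along $\delta$. This gives the formula for $\pi_*\cO_Y$ and the equality $\delta_*\cO_X=\cO_{A_0}$. Hence $\delta^*$ is injective, and it is onto $\Pic^0(X)$ because $h^1(\cO_X)=\dim A$. Since $\Pic^0(B)=0$, every morphism from $B$ to an abelian variety is constant, which gives the Albanese property. For $\xi\in\Xi$, the bundle $\delta^*P_\xi$ is the descent of $\cO_Y$ twisted by a character of $H$. Over $Z^\circ$ it is therefore pulled back from a line bundle on $Z^\circ$.

(2) We have $\pi^*\omega_X=\omega_B\bo\cO_A$ equivariantly, and $\omega_B^{-|H|}$ descends to an ample line bundle on $Z$. As $p_*\cO_X=\cO_Z$, this gives the first assertion. An abelian subvariety of $\Aut^0(X)$ acts trivially on the projective space $|\omega_X^{-k}|$, so its orbits lie in fibres of $p$. Its stabilizers are finite, so its dimension is at most $\dim A$.

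(3) By (2), an isomorphism is equivariant for some group isomorphism $u:A\to A'$. By (1), after a translation it restricts to an isomorphism $f$ from $B=\delta^{-1}(0)$ to $B'=\delta'^{-1}(0)$. The stabilizer of $\delta^{-1}(0)$ in $A$ is $\beta(H)$, and $\beta\eta$ acts on this fibre as $\eta$. This gives the stated form. The converse is clear.
\end{proof}

\subsection{The moduli spaces as product quotients}

Return to the notation of the introduction. By \cite[Theorems A, B, C and F]{DN}, the variety $N$ is normal and Gorenstein, and
\[
 \Pic(N)=\Z[\Theta_N],\qquad\omega_N\simeq\Theta_N^{-2n},
\]
with $\Theta_N$ ample. In particular $H^1(N,\cO_N)=0$. Moreover, $\Theta_N$ extends to a line bundle $\Theta_M$ on $M$, namely the inverse determinant of cohomology of $E\otimes E_0$ for a suitable fixed bundle $E_0$ of rank $r/n$. Grothendieck--Riemann--Roch for the family $x\mapsto E\otimes E_0\otimes x$ over $J$ gives
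\begin{equation}\label{theta}
 \pi^*\Theta_M\simeq\Theta_N\bo D_0,\qquad\phi_{D_0}=\frac{r^2}{n}\lambda.
\end{equation}

The action of $H$ on $N$ is faithful. Indeed, a stable bundle fixed by a point $\eta$ of order $k>1$ is the direct image of a stable bundle of rank $r/k$ on the associated cyclic cover \cite{NR75}. Such bundles depend on at most $r^2(g-1)/k+1<\dim M$ parameters. So $\eta$ acts nontrivially on $M$, and hence on $N$. Thus $M=X_{J,\id}$ is a product quotient with $B=N$.

In the exceptional case, $N$ is equivariantly isomorphic to $|2\Theta|=\PP^3$ \cite{NR69}. Here $J[2]$ acts by the unique irreducible projective representation whose commutator is the Weil pairing. Uniqueness has the following consequence.

\begin{lemma}\label{heisenberg}
Let $N,N'$ be exceptional moduli spaces for curves with Jacobians $J,J'$. An isomorphism $J[2]\to J'[2]$ is induced by conjugation by an isomorphism $N\to N'$ if and only if it preserves the Weil pairings. The normalizer of $H$ in $\Aut(N)$ is an extension of $\operatorname{Sp}(J[2])$ by $H$.
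\end{lemma}
\begin{proof}
It remains only to see that $H$ is its own centralizer in $\operatorname{PGL}_4$. The commutators of a centralizing element with lifts of $H$ form a character of $H$. By nondegeneracy, multiplying by an element of $H$ makes this character trivial. Schur's lemma then applies.
\end{proof}

\subsection{Isomorphisms of fixed-determinant spaces}

Put $E^{1}=E$ and $E^{-1}=E^\vee$. An isomorphism $SU_C(r,L)\to SU_{C'}(r,L')$ is \emph{standard} if it has the form $E\mapsto\sigma_*E^\epsilon\otimes L_1$, where $\sigma:C\to C'$ is an isomorphism, $\epsilon=\pm1$, and $\sigma_*L^\epsilon\otimes L_1^r\simeq L'$. There are finitely many standard isomorphisms.

\begin{theorem}\label{standard}
Let $C,C'$ have the same genus $g\geq2$, and suppose that $(g,r,d)$ is not exceptional. Then every isomorphism $N=SU_C(r,L)\to N'=SU_{C'}(r,L')$ is standard. Moreover, $H$ is normal in $\Aut(N)$ and $\Aut(N)/H=\Gamma$, compatibly with the actions on $H$.
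\end{theorem}

Following \cite{HR}, we recover a flag bundle of a general $E$ from the projective dual of the Hitchin discriminant in $T_E^*N$. The work lies in showing that the relevant map is finite and birational in low genus. In the next three lemmas we assume $(g,r)\neq(2,2)$, so that $\omega_C^r$ is very ample.

The stable locus $N^s$ is the smooth locus of $N$ \cite{NR69}. Its cotangent space at $E$ is $V_E=H^0(\cEnd_0E\otimes\omega_C)$, of dimension $\mu=(r^2-1)(g-1)$. Characteristic polynomials define the Hitchin map
\[
 h:T^*N^s\longrightarrow\mathcal A=\bigoplus_{i=2}^rH^0(\omega_C^i),\qquad\dim\mathcal A=\mu.
\]
For $\alpha\in\mathcal A$, let $C_\alpha$ be the spectral curve $y^r+\sum\alpha_iy^{r-i}=0$ in the total space of $\omega_C$. Let $\mathcal D\subset\mathcal A$ be the locus where $C_\alpha$ is singular. We use the following known facts.
\begin{enumerate}
\item[(H1)] For integral $C_\alpha$, direct image identifies torsion-free sheaves of rank one on $C_\alpha$ with Higgs bundles having characteristic polynomial $\alpha$. For smooth $C_\alpha$, the fibre $h^{-1}(\alpha)$ is open in a Prym variety \cite{Hitchin,BNR}.
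\item[(H2)] The regular functions on $T^*N^s$ are the pullbacks of those on $\mathcal A$. This holds because $T^*N^s$ has complement of codimension at least two in the moduli space of Higgs bundles; see \cite[Theorem~II.6]{Faltings} and \cite[Section~2]{ABGM}.
\item[(H3)] A general $E$ is \emph{very stable}, meaning that $V_E$ has no nonzero nilpotent element \cite{Laumon}. For such $E$, the weighted homogeneous map $h_E:V_E\to\mathcal A$ satisfies $h_E^{-1}(0)=0$, so it is finite and surjective.
\end{enumerate}

The first lemma is a form of the usual invariance of the discriminant; compare \cite{KP,HR,ABGM}.

\begin{lemma}\label{discriminant}
The scheme $\Sigma=\{(o,\alpha):o\in\operatorname{Sing}C_\alpha\}$ is irreducible of dimension $\mu-1$. For general $\alpha\in\mathcal D$, the curve $C_\alpha$ is integral and its only singularity is one node. The map of cotangent bundles induced by an isomorphism $N\to N'$ identifies $h^{-1}(\mathcal D)$ with $h'^{-1}(\mathcal D')$.
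\end{lemma}
\begin{proof}
For $r\geq3$, a singularity at $o=(x,y)$ imposes three independent affine conditions, which determine $\alpha_r(x)$, $\alpha_r'(x)$ and $\alpha_{r-1}(x)$. So $\Sigma$ is an affine bundle over the total space of $\omega_C$. For $r=2$ the conditions are $y=\alpha_2(x)=\alpha_2'(x)=0$, and $\Sigma$ is a vector bundle of rank $\mu-2$ over $C$. This proves the first assertion.

Choose $\alpha_r$ with a double zero at a general point $x$ and simple zeros elsewhere. If $r=2$, its spectral curve has one node and no other singularity. If $r\geq3$, choose $\alpha_{r-1}$ with a simple zero at $x$, and consider the pencil $y^r+t\alpha_{r-1}y+\alpha_r$. Its base locus is finite, and its member $t=0$ is singular only at $(x,0)$. By Bertini's theorem a general member is singular only at $(x,0)$, where it has a node. In both cases the proper map $\Sigma\to\mathcal D$ has a fibre which is one reduced point. The same then holds for the general fibre, so the general singular $C_\alpha$ has one node and no other singularity. It is integral, since spectral curves of degrees $r_1$ and $r_2$ have intersection number $r_1r_2(2g-2)\geq2$.

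Let $C_\alpha$ be such a curve, with node $o$ and normalization map $\iota$. Every torsion-free sheaf of rank one on $C_\alpha$ is the kernel of a surjection $\iota_*\mathcal L\to k(o)$ for some line bundle $\mathcal L$. Varying the surjection gives a nonconstant family over $\PP^1$, whose direct images on $C$ have constant determinant. The fibre $h^{-1}(\alpha)$ is nonempty by (H3), and stability is an open condition. So this fibre receives a nonconstant rational map from $\PP^1$. By (H1), no fibre over $\mathcal A\setminus\mathcal D$ does. By (H2), an isomorphism $N\to N'$ induces an isomorphism $\mathcal A\to\mathcal A'$ compatible with the Hitchin maps. It must therefore identify $\mathcal D$ with $\mathcal D'$.
\end{proof}

Let $\Fl_E\to C$ be the bundle whose fibre over $x$ consists of the nilpotent endomorphisms of $E_x$ of rank one, up to scale. These are the tensors $\nu=v\otimes w$ with $v\in E_x$, $w\in E_x^\vee$ and $w(v)=0$. Thus $\Fl_E$ is the bundle of flags consisting of a line inside a hyperplane, and $\dim\Fl_E=2r-2$. Each $\varphi\in V_E$ defines a section
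\[
 \widehat\varphi(x,\nu)=\tr(\varphi(x)\nu)
\]
of $\cO(1)\otimes\omega_C$ on $\Fl_E\subset\PP(\cEnd_0E)$. This line bundle is ample for stable $E$, because $\cEnd_0E\otimes\omega_C$ is semistable of positive degree.

\begin{lemma}\label{bpf}
If $E\in N^s$ is very stable, the sections $\widehat\varphi$ have no common zero. They therefore define a finite morphism $\tau_E:\Fl_E\to\PP(T_EN)$.
\end{lemma}
\begin{proof}
Suppose $(x,\nu)$ is a common zero. By Serre duality there is $\psi\in H^0(\cEnd_0E(x))$ with polar part $\nu$. In a suitable local frame only one entry of $\psi$ has a pole. So for $t\in\C$, every minor of $t-\psi$ has at most a simple pole. Since $H^0(\cO_C(x))=\C$, the characteristic polynomial of $\psi$ has constant coefficients. For $t$ not a root, the resolvent $(t-\psi)^{-1}$ then has at most a simple pole. The resolvents span the finite-dimensional algebra $\C[\psi]$, so
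\[
 \C[\psi]\subset H^0(\cEnd E(x)).
\]
A nonzero nilpotent in $\C[\psi]$, multiplied by a nonzero section of $\omega_C(-x)$, would contradict very stability. Hence $\C[\psi]\simeq\C^k$, with $k\geq2$ because $\psi$ is not scalar.

Let $e\neq0,1$ be an idempotent in $\C[\psi]$, and let $\ell$ be the rank of its polar part. Let $E_1,E_2\subset E$ be the subbundles that are generically its image and kernel, of ranks $r_1,r_2$. Semicontinuity of rank, applied to $e$ and $1-e$, gives $\ell\leq\min(r_1,r_2)$. The subsheaf $E_1\oplus E_2$ consists of the local sections $v$ with $ev$ regular, so it has colength $\ell$ in $E$. Very stability gives $\Hom(E/E_i,E_i\otimes\omega_C)=0$. By Riemann--Roch,
\[
 0\geq\sum_{i=1}^2\chi\bigl((E/E_i)^\vee\otimes E_i\otimes\omega_C\bigr)=2r_1r_2(g-1)-r\ell.
\]
But $r\ell\leq r\min(r_1,r_2)\leq2r_1r_2$. Hence $g=2$ and $r_1=r_2=\ell$. As this holds for every such idempotent, $k=2$. Then $e$ is a linear combination of $1$ and $\psi$, so $\ell=1$. This forces $(g,r)=(2,2)$, which we excluded.
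\end{proof}

\begin{lemma}\label{birational}
For general $E\in N$, the map $\tau_E$ is birational onto its image $\mathcal C_E$. Moreover, $\mathcal C_E$ is the union of the dual varieties of the irreducible components of the cone $h_E^{-1}(\mathcal D)\subset V_E$.
\end{lemma}
\begin{proof}
\emph{Evaluation at a general point.}
We claim that $\ev_x:V_E\to\mathfrak{sl}(E_x)$ is onto for general $E$ and $x$. By Serre duality it suffices that $H^0(\cEnd_0E(x))=0$. The stack of bundles with determinant $L$ is irreducible, so one example is enough.

Let $u_1,u_2\in\operatorname{GL}_r$ be the clock and shift matrices, whose commutator is a primitive $r$-th root of unity $\zeta$. They generate $(\Z/r)^2\subset\operatorname{PGL}_r$, and $\mathfrak{sl}_r$ is the sum of the nontrivial characters of this group. Send the first two pairs of standard generators of $\pi_1(C)$ to $(u_1,u_2)$ and $(u_1,u_2^k)$, and the others to $1$. The resulting flat projective bundle has topological type $\zeta^{1+k}$. For suitable $k$ it is therefore $\PP(E)$ with $\det E\simeq L$. Then $\cEnd_0E$ is a sum of nontrivial line bundles $\eta$ of degree zero. For each of them $h^0(\omega_C\otimes\eta^{-1})=g-1>0$, so Riemann--Roch gives $H^0(\eta(x))=0$ for general $x$. This proves the claim.

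\medskip\noindent
\emph{Singular members of the linear system.}
Trivialize $E$ and $\omega_C$ near $x$, and let $z$ be a local coordinate. The tangent space at $\nu$ to the cone of rank-one nilpotents is $[\mathfrak{gl}_r,\nu]$. Thus the divisor of $\widehat\varphi$ is singular at $(x,\nu)$ exactly when
\begin{equation}\label{singular}
 [\varphi(x),\nu]=0,\qquad\tr(\varphi'(x)\nu)=0.
\end{equation}
For $\nu=v\otimes w$, the first condition says that $v$ and $w$ are eigenvectors of $\varphi(x)$ and its transpose for a common eigenvalue $y$. On the other hand, the differential of $\det(y-\varphi)$ at $(x,y)$ is
\[
 \tr\bigl(\operatorname{adj}(y-\varphi(x))\,(dy-\varphi'(x)\,dz)\bigr).
\]
If $y-\varphi(x)$ has corank one, then $v,w$ are unique up to scale and the adjugate is a nonzero multiple of $v\otimes w$. So $(x,y)$ is singular on the spectral curve if and only if $w(v)=0$ and $v\otimes w$ satisfies \eqref{singular}. If the corank is at least two, then $(x,y)$ is singular. In that case the two equations $w(v)=w(\varphi'(x)v)=0$ also have a solution on the product of the projectivized eigenspaces.

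Let $I\subset\Fl_E\times V_E$ be defined by \eqref{singular}. We have shown that its image in $V_E$ is $h_E^{-1}(\mathcal D)$. Let $I^0$ be the part of $I$ over the dense open set where $\tau_E$ is an immersion. It is a vector bundle of rank $\mu-(2r-1)$, so it is irreducible of dimension $\mu-1$.

\medskip\noindent
\emph{The corank is one at a general point of $I^0$.}
Fix a general $(x,\nu)$, and suppose first that $r\geq3$. Choose a basis with $\nu=e_1\otimes e_r^\vee$. The map $\varphi(x)\mapsto y-\varphi(x)$ identifies the centralizer of $\nu$ in $\mathfrak{sl}_r$ with the matrices whose first column and last row vanish. Corank one means that the remaining block of size $r-1$ is invertible. Since $\ev_x$ is onto, the fibre of $I^0$ maps onto a subspace of codimension at most one in this space of blocks. The determinant is irreducible of degree $r-1\geq2$, so it does not vanish on that subspace.

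Suppose next that $r=2$ and the corank is always two. Then the fibre of $I^0$ lies in $\ker\ev_x$. Both spaces have codimension three, so they are equal. Varying $\nu$ in \eqref{singular} shows that every $\varphi$ vanishing at a general point $x$ vanishes there to second order. Differentiating a local family $\varphi_x\in\ker\ev_x$ with respect to $x$ now shows that $\ker\ev_x$ is independent of $x$. It is therefore zero, contrary to $\mu=3g-3>3$.

\medskip\noindent
\emph{Conclusion.}
The map $I^0\to\Sigma$ sending $(x,\nu,\varphi)$ to $((x,y),h_E(\varphi))$ has finite fibres on the corank-one locus. It is dominant by Lemma~\ref{discriminant}. So at a general point of $I^0$, the spectral curve has just one singular point, and $(x,\nu)$ is the only singular point of the divisor of $\widehat\varphi$. A hyperplane tangent to $\mathcal C_E$ at a general point gives a divisor singular at every preimage of that point. Hence $\tau_E$ is birational onto $\mathcal C_E$.

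It also follows that $I^0\to V_E$ is generically injective. The closure of its image is the cone over the dual variety of $\mathcal C_E$. This cone is thus a hypersurface, and so a component of $h_E^{-1}(\mathcal D)$. By biduality its dual variety is $\mathcal C_E$.

Finally, any component of the hypersurface $h_E^{-1}(\mathcal D)$ is dominated by a component of $I$. Differentiate the equation $\widehat\varphi(x,\nu)=0$ along the latter. By generic smoothness, the tangent hyperplane at a general point $\varphi$ is given by $\tau_E(x,\nu)$. So the dual variety of every component lies in $\mathcal C_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{standard}]
Suppose $(g,r)\neq(2,2)$. Let $f:N\to N'$ be an isomorphism and let $E$ be general. By Lemmas~\ref{discriminant} and~\ref{birational}, the differential of $f$ identifies $\mathcal C_E$ with $\mathcal C_{f(E)}$. Passing to normalizations gives $\Fl_E\simeq\Fl_{f(E)}$. The fibres of these bundles are rational, so this isomorphism covers an isomorphism $\sigma:C\to C'$. For $r=2$ we have $\Fl_E=\PP(E)$. For $r\geq3$, the only extremal contractions of $\Fl_E$ over $C$ are the projections to $\PP(E)$ and $\PP(E^\vee)$. In both cases $f(E)\simeq\sigma_*E^\epsilon\otimes L_1$ for some $\epsilon$ and $L_1$. There are finitely many standard isomorphisms, so $f$ agrees with one of them on a dense set, and hence everywhere.

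A standard automorphism with data $(\sigma,\epsilon)$ exists if and only if $r\mid d-\epsilon d$. It is then unique modulo $H$, and it acts on $H$ by $\epsilon\sigma_*$. It acts on $\mathcal A$ by $\alpha_i\mapsto\epsilon^i\sigma_*\alpha_i$. If it belongs to $H$, this action is trivial. Then $\sigma=1$, because $\omega_C^r$ is very ample, and $\epsilon=1$ if $r\geq3$. For $r=2$ the sign is redundant, since $E^\vee\simeq E\otimes L^{-1}$. This gives $\Aut(N)/H=\Gamma$.

Now let $g=r=2$, with $d$ odd. Then $N$ is the base locus of a pencil of quadrics in $\PP^5$, and $C$ is the double cover of the pencil branched at its six singular members \cite{Newstead,NR69}. Since $N\not\simeq\PP^3$, the degree of $L'$ is odd too. Isomorphisms $N\to N'$ are linear, so $C\simeq C'$, and it suffices to treat automorphisms. Those acting trivially on the pencil are the $2^5$ sign changes in diagonalizing coordinates. The image of $\Aut(N)$ in $\operatorname{PGL}_2$ preserves the six points, so it has order at most $|\Aut(C)|/2$. Hence $|\Aut(N)|\leq16\,|\Aut(C)|$. A standard automorphism acts through $\sigma$ on $H^3(N,\Q)\simeq H^1(C,\Q)$, since this isomorphism is defined by the universal endomorphism bundle \cite{MN}. So there are exactly $16\,|\Aut(C)|$ standard automorphisms, and they exhaust $\Aut(N)$.
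\end{proof}

\section{Equivalences from a product quotient}\label{secequiv}

In this section $B$, $H$, $A$, $\beta$ and $X$ are as in Section~\ref{secquotients}. We collect some facts on kernels for singular schemes, decide when an equivalence of covers descends, and then show that every equivalence arises by descent.

We use the following results of Orlov \cite[Corollary~2.20, Propositions~3.2--3.3 and Section~4]{Orlov}. An equivalence $F:\Db(A)\to\Db(A')$ between abelian varieties has a kernel which is a shifted sheaf. It determines an isometry by
\begin{equation}\label{orlov}
 FT_xM_\xi F^{-1}\simeq T_{ax+b\xi}M_{cx+e\xi},\qquad\gamma(F)=\mat abce.
\end{equation}
Every isometry arises in this way, and $\gamma(F)=\id$ if and only if $F\simeq T_xM_\xi[j]$ for some $x,\xi,j$. Only finitely many abelian varieties are derived equivalent to a given one.

\subsection{Kernels on singular schemes}

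Let $V$ be a projective variety of positive dimension and $W$ a projective scheme. Every equivalence $\Phi:\Db(V)\to\Db(W)$ is the integral transform with some kernel $K\in\Dqc(V\times W)$ \cite[Section~9]{LO}. An object $P\in\Db$ is perfect if and only if $\bigoplus_i\Hom(P,E[i])$ is finite-dimensional for all $E\in\Db$. Conversely, an object $E\in\Dqc$ lies in $\Db$ if and only if this space is finite-dimensional for all perfect, that is, compact, objects $P$; see \cite{Ballard}.

Thus $\Phi$ identifies the perfect complexes, and $K$ induces an equivalence on $\Dqc$. By \cite[Theorem~1.2]{BFN}, $K$ has an inverse for convolution. For a projective scheme $S$, convolution with $K$ is then an equivalence $\Dqc(S\times V)\to\Dqc(S\times W)$. It preserves $\Db$ and commutes with derived restriction to points of $S$. Applying this to the diagonal gives
\[
 K\in\Db(V\times W),\qquad H^0(W,\cO_W)=\End(K)=H^0(V,\cO_V)=\C.
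\]
In particular, $W$ is connected.

\begin{lemma}\label{points}
Let $S,V$ be projective schemes and $Q\in\Db(S\times V)$. Suppose that the derived fibre $Q_s$ at a closed point is the structure sheaf of $\ell$ distinct points. Then, over a neighbourhood of $s$, the complex $Q$ is a line bundle on a closed subscheme which is finite \'etale of degree $\ell$.
\end{lemma}
\begin{proof}
By Nakayama's lemma, $\Supp Q_s$ is the fibre of $\Supp Q$ over $s$. After shrinking $S$, the support of $Q$ is therefore finite over $S$. The direct image of $Q$ on $S$ has derived fibre $\C^\ell$ in degree zero at $s$, so it is a vector bundle near $s$. Hence $Q$ is a sheaf, flat over $S$. It is locally cyclic by Nakayama's lemma, so it is a line bundle on a finite flat subscheme. This subscheme is \'etale near its reduced fibre over $s$.
\end{proof}

It follows that a kernel inducing the identity functor is a line bundle on the diagonal. Evaluation on the structure sheaf shows that this bundle is trivial. So kernels of equivalences are unique. From now on, isomorphisms of integral functors are understood as isomorphisms of kernels.

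Let $\mathsf R(W)=\Aut^0(W)\ltimes\Pic^0(W)$. This connected algebraic group embeds in $\Aut\Db(W)$ by $(f,R)\mapsto f_*M_R$. We need the following singular version of a part of Rouquier's theorem \cite[Th\'eor\`eme~4.18]{Rouquier}; the proof follows the same idea.

\begin{lemma}\label{rouquier}
Conjugation by $\Phi$ induces an isomorphism between the largest abelian subvarieties of $\mathsf R(V)$ and $\mathsf R(W)$.
\end{lemma}
\begin{proof}
Let $S\subset\mathsf R(V)$ be an abelian subvariety. The kernels of its elements form a family in $\Db(S\times V\times V)$, given by a line bundle on a graph. Conjugating by $K$ gives $Q\in\Db(S\times W\times W)$, whose derived fibre at $(s,w)$ is $\Phi s\Phi^{-1}(k(w))$. At $s=0$ this is $k(w)$.

By Lemma~\ref{points} and the properness of $W$, the functor $\Phi s\Phi^{-1}$ takes skyscrapers to skyscrapers for all $s$ in a neighbourhood of $0$. This neighbourhood generates $S$, so the same holds for all $s$. By Lemma~\ref{points} again, $Q$ is a line bundle on the graph of a morphism $S\times W\to W$. The map of $W$ at $s$ is inverse to the map at $-s$. So $Q$ defines a morphism $S\to\mathsf R(W)$, which is an injective homomorphism. The same argument applies to $\Phi^{-1}$.
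\end{proof}

By Lemma~\ref{quotient}, the largest abelian subvariety of $\mathsf R(X)$ is $G=A\times\widehat A_0$. It acts by the functors
\[
 S_{x,\xi}=t_{x*}M_{\delta^*P_\xi},\qquad\text{and}\qquad
 \pi^*S_{x,\xi}\simeq(\id\bo T_xM_{\widehat q\xi})\,\pi^*.
\]
We regard $\Xi$ as a subgroup of $G$, so that $G/\Xi=A\times\widehat A$. Part (2) of the next lemma is a familiar phenomenon on abelian varieties; compare \cite{Polishchuk}.

\begin{lemma}[Invariant objects]\label{invariant}
\begin{enumerate}
\item Let $V$ be projective, $E\in\Db(V)$, and let $\iota$ be a morphism from a smooth projective curve to $\Supp E$. There is $\rho>0$ such that $\iota^*R^\rho$ is trivial for every line bundle $R$ for which $E\otimes R$ is a shift of $E$.
\item Let $S\subset G$ be an abelian subvariety fixing the isomorphism class of a nonzero object $E\in\Db(X)$. Then the induced map $(u,v):S\to A\times\widehat A$ satisfies $\widehat uv=\widehat vu$.
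\end{enumerate}
\end{lemma}
\begin{proof}
Put $\mathcal F=\bigoplus_i\mathcal H^i(E)$. Pullbacks in this proof are underived.

(1) The sheaf $\iota^*\mathcal F$ has rank $\rho>0$ and is unchanged by tensoring with $\iota^*R$. Take determinants.

(2) Choose $x_0\in\Supp\mathcal F$, and let $\mathcal G\neq0$ be the pullback of $\mathcal F$ under $S\to X$, $s\mapsto u(s)\cdot x_0$. Then $t_s^*\mathcal G\simeq\mathcal G\otimes P_{\widehat uv(s)}$ for all $s$. So $\mathcal G$ is locally free of some rank $\rho>0$, and $\rho\,\widehat uv=\phi_{\det\mathcal G}$ is symmetric.
\end{proof}

\subsection{Descent and linearization}

Let $\beta':H\to A'$ be a second marking, with quotient map $\pi':Y'=B\times A'\to X'$. Let $R\in\Pic(B)$, and let $F:\Db(A)\to\Db(A')$ be an equivalence with kernel $\mathcal E$. The equivalence $\widetilde\Phi=M_R\bo F:\Db(Y)\to\Db(Y')$ has kernel
\[
 \widetilde K=\Delta_*R\bo\mathcal E,
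\]
which is a shifted simple sheaf. Suppose that $\widetilde K$ is linearized for the diagonal action of $H$. It then descends to $(Y\times Y')/H$, and we let $K$ be the direct image of this descent on $X\times X'$. We call the functor $\Phi$ with kernel $K$ a \emph{descent} of $\widetilde\Phi$. Flat base change gives
\begin{equation}\label{intertwine}
 \pi'^*\Phi\simeq\widetilde\Phi\pi^*,\qquad\Phi\pi_*\simeq\pi'_*\widetilde\Phi.
\end{equation}
For smooth varieties the next lemma is contained in \cite{Ploog,KS}.

\begin{lemma}\label{descent}
A descent $\Phi:\Db(X)\to\Db(X')$ is an equivalence.
\end{lemma}
\begin{proof}
The identity functor is a direct summand of $\pi_*\pi^*$, and likewise for $\pi'$. So $\pi^*$ is faithful, and $\Phi$ is faithful by \eqref{intertwine}. For a finite \'etale map, direct image is also left adjoint to pullback. Together with \eqref{intertwine}, this shows that $\Hom(\pi_*E,E')$ and $\Hom(\Phi\pi_*E,\Phi E')$ have the same finite dimension. Every object is a summand of some $\pi_*E$, so $\Phi$ is fully faithful. Its image is closed under summands and contains the image of $\pi'_*$. Hence it is all of $\Db(X')$.
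\end{proof}

The following criterion extends \cite[Lemma~3.5]{Zuo} to arbitrary markings. It also allows the obstructions of the two factors to cancel, which happens for $M$ when $n>1$.

\begin{proposition}\label{linearization}
Write $\gamma(F)=\smat abce$, and choose a line bundle $D$ on $A$ with $\phi_D=\widehat ac$. The kernel $\widetilde K$ admits a diagonal $H$-linearization if and only if
\[
 a\beta=\beta',\qquad c\beta=0,\qquad R\bo D\in\pi^*\Pic(X).
\]
\end{proposition}
\begin{proof}
The isometry identities make $\widehat ac$ symmetric, so $D$ exists. The kernel $\widetilde K$ is invariant if and only if both $R$ and $\mathcal E$ are. By \eqref{orlov}, $\mathcal E$ is invariant if and only if $a\beta=\beta'$ and $c\beta=0$. The third condition implies that $R$ is invariant. We may therefore assume that $R$ and $\mathcal E$ are invariant, and then so is $D$.

If an abelian group preserves the isomorphism class of a simple sheaf $\mathcal F$, the lifts of its elements to $\mathcal F$ form a central extension by $\C^*$. Let $o(\mathcal F)$ be the commutator pairing of this extension. It is multiplicative under exterior products and under tensoring with invariant line bundles. For the finite group $H$, it is trivial if and only if $\mathcal F$ is linearizable. So it suffices to prove that $o(\mathcal E)=o(D)$ on $H$.

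Let $x\in A$ act on $A\times A'$ by the translation $g_x=t_{(x,ax)}$. The action of $H$ is the restriction of this action along $-\beta$. By \eqref{orlov},
\[
 g_x^*\mathcal E\simeq\mathcal E\otimes p_2^*P_{cx}.
\]
Let $\mathcal N$ be the pullback of the Poincar\'e bundle under
\[
 A\times A'\longrightarrow A'\times\widehat{A'},\qquad(z,y)\longmapsto(y-az,cz).
\]
This map is $H$-invariant because $c\beta=0$, so $o(\mathcal N)=1$. It intertwines $g_x$ with translation by $(0,cx)$, so
\[
 g_x^*\mathcal N\simeq\mathcal N\otimes(P_{-\widehat acx}\bo P_{cx}).
\]
Hence $\mathcal E_0=\mathcal E\otimes\mathcal N^{-1}\otimes p_1^*D^{-1}$ is invariant under every $g_x$. Its commutator pairing is therefore defined on the whole group $A(\C)$. This group is divisible, so the pairing is trivial whenever one argument is torsion. Thus $o(\mathcal E_0)=1$ on $H$, as required.
\end{proof}

\subsection{The structure of an arbitrary equivalence}

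\begin{theorem}\label{structure}
Let $X=X_{A,\beta}$, let $W$ be a projective scheme, and let $\Phi:\Db(X)\to\Db(W)$ be an equivalence. There are a marking $\beta':H\to A'$ and an isomorphism $W\simeq X_{A',\beta'}$ under which $\Phi$ is a descent of $M_R\bo F$, for some $R\in\Pic(B)$ and some equivalence $F:\Db(A)\to\Db(A')$.
\end{theorem}
\begin{proof}
For a closed point $w\in W$, put $E_w=\Phi^{-1}(k(w))$.

\medskip\noindent
\emph{Step 1: each $E_w$ is supported in one fibre of $p$.}
This is the usual use of the Serre functor \cite{BO,Toda}. Let $\omega_W^\bullet$ be the dualizing complex. For perfect $P$, the object $P\otimes\omega_W^\bullet$ represents $\Hom(P,-)^\vee$ on $\Db(W)$. Hence
\begin{equation}\label{serre}
 \Phi^{-1}(P\otimes\omega_W^\bullet)\simeq\Phi^{-1}(P)\otimes\omega_X[\dim X].
\end{equation}
Taking $P=\cO_W$ shows that $\omega_W^\bullet$ is perfect. It is therefore a shifted line bundle.

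Let $P$ be the Koszul complex on generators of the maximal ideal at $w$, a perfect complex with support $\{w\}$. Then $P\otimes\omega_W^\bullet$ is a shift of $P$. By \eqref{serre} and Lemma~\ref{invariant}(1), $\omega_X$ has degree zero on every curve in $\Supp\Phi^{-1}(P)$. This support thus has finite image in $Z$.

For $E\in\Db(W)$, each of the graded spaces $\Hom^\bullet(P,E)$, $\Hom^\bullet(k(w),E)$ and $\Hom^\bullet(E,k(w))$ is nonzero exactly when $w\in\Supp E$. The same holds on $X$. So for a closed point $x\in X$,
\begin{equation}\label{supports}
 x\in\Supp E_w\iff w\in\Supp\Phi(k(x))\iff x\in\Supp\Phi^{-1}(P).
\end{equation}
Since $E_w$ is indecomposable, its support is connected. It therefore lies over a single point $\bar p(w)\in Z$. By \eqref{supports}, the map $\bar p$ is surjective on closed points.

The sets $\Supp E_w$ are the fibres of the support of the inverse kernel. It follows that $\bar p$ is continuous. It also follows that, for closed $Z'\subset Z$, the functor $\Phi^{-1}$ takes complexes supported over $Z'$ to complexes supported over $Z'$. The same is true of $\Phi$, because $\Hom^\bullet(\Phi E,k(w))=\Hom^\bullet(E,E_w)$.

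Let $X_1$ and $W_1$ be the open subschemes lying over $B_{\mathrm{reg}}/H$. Thus $X_1$ is the smooth locus of $X$. Passing to Verdier quotients, $\Phi$ induces an equivalence
\begin{equation}\label{open}
 \Db(X_1)\simeq\Db(W_1).
\end{equation}
For $w\in W_1$ the complex $E_w$ is perfect, and hence so is $k(w)$. Thus $W_1$ is smooth. It is connected because $\Db(X_1)$ is indecomposable \cite[Proposition~3.10]{Huybrechts}.

\medskip\noindent
\emph{Step 2: the group $\Xi$ acts on $\Db(W)$ by line bundles.}
By Lemma~\ref{rouquier}, we may identify $G$ with the largest abelian subvariety of $\mathsf R(W)$. Let $A'$ be its image in $\Aut^0(W)$. As $\Aut^0(W)$ is also a subgroup of $\mathsf R(W)$, maximality gives $A'\subset G$. Hence
\[
 G=A'\times\Lambda,\qquad\Lambda=G\cap\Pic^0(W),
\]
and $\Lambda$ is an abelian variety. We claim that $\Xi\subset\Lambda$.

Let $t\in\Xi$, and let $t'$ be its component in $A'$. If $\bar p(w)\in Z^\circ$, then $S_tE_w\simeq E_w$ by Lemma~\ref{quotient}(1), so the automorphism $t'$ fixes $w$. Such points are dense in the variety $W_1$, so $t'$ is the identity on $W_1$. Write $t'=(x,\xi)\in A\times\widehat A_0$. By \eqref{open}, the complexes $S_{x,\xi}E$ and $E$ have isomorphic restrictions to $X_1$ for every $E\in\Db(X)$. Taking for $E$ a general skyscraper gives $x=0$. Taking $E=\cO_X$ shows that $\delta^*P_\xi$ is trivial on $X_1$. Since $X$ is normal, $\xi=0$. Thus $t'=0$, proving the claim.

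\medskip\noindent
\emph{Step 3: the isometry and the marking.}
By Step 2, $A\times\widehat A=G/\Xi$ is the direct product of $A'$ and $\Lambda/\Xi$. Let $i_1,i_2$ be the inclusions of these factors. Let $j(x,\xi)=(\xi,-x)$ be the standard isomorphism from $A\times\widehat A$ to its dual; it satisfies $\widehat j=-j$. The group $A'$ fixes $\Phi^{-1}(\cO_W)$, and $\Lambda$ fixes every $E_w$. Lemma~\ref{invariant}(2) therefore gives $\widehat{i_1}ji_1=0$ and $\widehat{i_2}ji_2=0$.

Since $j$ is an isomorphism, so is $\widehat{i_1}ji_2:\Lambda/\Xi\to\widehat{A'}$. Use it to identify these two varieties. Then $(i_1,i_2)$ pulls $j$ back to the standard isomorphism for $A'\times\widehat{A'}$. This says that its inverse
\[
 \gamma_0=\mat abce:A\times\widehat A\longrightarrow A'\times\widehat{A'}
\]
is an isometry. It takes $\Lambda/\Xi$ onto $0\times\widehat{A'}$.

The inclusion $i_1=(\widehat e,-\widehat c)$ factors through $G$, so $\widehat c$ factors through $\widehat q$. Dually, $c$ factors through $q$, that is, $c\beta=0$. As $\gamma_0$ is injective, $\beta'=a\beta$ is a marking. Let $\pi':Y'=B\times A'\to X'=X_{A',\beta'}$ be the quotient map.

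\medskip\noindent
\emph{Step 4: points go to orbits.}
Choose an equivalence $F_0$ with $\gamma(F_0)=\gamma_0$, and let $Q\in\Db(W\times Y')$ be the kernel of the faithful functor
\[
 \Psi=(\id\bo F_0)\,\pi^*\Phi^{-1}:\Db(W)\longrightarrow\Db(Y').
\]
Since $\gamma_0(\beta\eta,0)=(\beta'\eta,0)$, the functor $\id\bo F_0$ intertwines the deck transformations of $Y$ and $Y'$. So $Q$ is invariant under the action of $H$ on $Y'$.

By Step 1, the support of $Q_w=\Psi(k(w))$ has finite image in $B$. Since $\Lambda$ fixes $E_w$, the complex $Q_w$ is unchanged by tensoring with $\cO_B\bo P_\xi$ for all $\xi\in\widehat{A'}$. By Lemma~\ref{invariant}(1) and the divisibility of $\widehat{A'}$, all these bundles are trivial on any smooth projective curve mapping to $\Supp Q_w$. Such a curve maps to a point of $A'$. Hence $\Supp Q_w$ is finite.

Adjunction and the inclusion $\Xi\subset\Lambda$ give
\begin{equation}\label{homs}
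 \Hom(Q_w,Q_{w'}[i])\simeq\bigoplus_{t\in\Xi}\Hom(E_w,S_tE_{w'}[i])
 \simeq\Hom(k(w),k(w')[i])^{\oplus|H|}.
\end{equation}
In particular, $\dim\End(Q_w)=|H|$. The support of $Q_w$ is nonempty and stable under the free action of $H$. It is therefore a single orbit, and the summand at each of its points is simple and has no negative self-extensions. Such a summand is a shifted skyscraper \cite[Lemma~4.5]{Huybrechts}; the proof there, which maps the top cohomology sheaf to the socle of the bottom one, does not use smoothness. By invariance, the shifts agree along the orbit.

Now apply Lemma~\ref{points} and the connectedness of $W$. We find that $Q=\mathcal L[k]$, where $\mathcal L$ is a line bundle on an $H$-stable closed subscheme $\widetilde W\subset W\times Y'$, and $\widetilde W\to W$ is an $H$-torsor. The equivariant projection $\widetilde W\to Y'$ descends to a morphism $\vartheta:W\to X'$, and $\widetilde W=W\times_{X'}Y'$.

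\medskip\noindent
\emph{Step 5: $\vartheta$ is an isomorphism.}
By \eqref{homs}, $\vartheta$ is injective on closed points. Suppose that it kills a nonzero tangent vector at $w$, given by a subscheme $\zeta$ of length two. Then $\Psi(\cO_\zeta)$ is a shift of a direct sum of skyscrapers. So $\Psi$ kills the nonzero class of $\cO_\zeta$ in $\operatorname{Ext}^1(k(w),k(w))$, contrary to faithfulness. Thus $\vartheta$ is a closed immersion.

If a closed point $y\in Y'$ were not in the image of $\widetilde W$, then $k(y)$ would be right orthogonal to the image of $\Psi$. By adjunction $\pi_*(\id\bo F_0)^{-1}k(y)$ would vanish, which is impossible. So $\vartheta$ is surjective. It is an isomorphism because $X'$ is reduced.

\medskip\noindent
\emph{Step 6: $\Phi$ is a descent.}
Identify $W$ with $X'$ and $\widetilde W$ with $Y'$, so that $\Psi\simeq M_{\mathcal L}\pi'^*[k]$. Since $\Pic^0(B)=0$, the see-saw principle gives $\mathcal L=R^{-1}\bo L'$. Put $F=M_{L'}^{-1}F_0[-k]$. Then $\pi'^*\Phi\simeq(M_R\bo F)\pi^*$. If $K$ and $\widetilde K$ are the kernels of $\Phi$ and $M_R\bo F$, this gives
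\begin{equation}\label{summands}
 (\pi\times\pi')^*K\simeq\bigoplus_{\eta\in H}(\eta\times\id)^*\widetilde K.
\end{equation}
The $B\times B$ factors of these summands are line bundles on the graphs of the distinct elements of $H$. By the K\"unneth formula, there are no nonzero morphisms between distinct summands. The natural $H\times H$-linearization of the left side therefore permutes the summands as it permutes the graphs. This action is transitive, and the stabilizer of $\widetilde K$ is the diagonal subgroup. So $\widetilde K$ is linearized for the diagonal, and the linearized object \eqref{summands} is induced from it. Equivalently, $K$ is the descent of $\widetilde K$.
\end{proof}

Theorem~\ref{structure}, Lemma~\ref{descent} and Proposition~\ref{linearization} together give the classification for every product quotient.

\begin{corollary}\label{general}
The partners of $X=X_{A,\beta}$ are the varieties $X_{A',a\beta}$, where $\smat abce:A\times\widehat A\to A'\times\widehat{A'}$ runs through the isometries such that $c\beta=0$ and $\widehat ac=\phi_D$ for the restriction $D$ of some line bundle on $X$ to a free $A$-orbit. They form finitely many isomorphism classes.
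\end{corollary}

Finiteness holds because there are finitely many $A'$, each with finitely many markings.

\begin{remark}
Corollary~\ref{general} also covers curves of genus one, for which $U_C(r,d)\simeq\operatorname{Sym}^nC\simeq(\PP^{n-1}\times C)/C[n]$. With $B=\PP^1$ and $H$ cyclic, the quotients are elliptic ruled surfaces, whose partners were found by Uehara \cite{Uehara}.
\end{remark}

\section{Fourier--Mukai partners}\label{secpartners}

We now take $B=N$, $H=J[r]$ and $X=M$. We identify $J/J[r]$ with $J$, so that $q=[r]$. Pullback by $[r]$ is surjective on $\Pic^0(J)$ and multiplies $\phi_D$ by $r^2$. So $\cO_N\bo D$ descends to $M$ if and only if $\phi_D\in r^2\Hom(J,\widehat J)$. With \eqref{theta}, this gives
\begin{equation}\label{picard}
 \Theta_N^m\bo D\in\pi^*\Pic(M)\iff\phi_D\equiv\frac{mr^2}{n}\lambda\pmod{r^2\Hom(J,\widehat J)}.
\end{equation}

\subsection{The classification and the Torelli theorem}

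\begin{proof}[Proof of Theorem~\ref{main}]
If \eqref{criterion} holds, then $c$ kills $H$ and $r^2$ divides $\widehat ac$. So $X_{A,\beta}$ is a partner, by Corollary~\ref{general} and \eqref{picard}.

Conversely, Theorem~\ref{structure} writes any partner as $X_{A,\beta}$, with a linearized equivalence $M_{\Theta_N^m}\bo F$ between the covers. Since $\dim A=g$, the marking $\beta$ maps $H$ onto $A[r]$. Tensor the kernel with the linearized bundle $\pi^*\Theta_M^{-m}$ on the source. This replaces $F$ by $FM_{D_0}^{-m}$ and reduces us to $m=0$. Proposition~\ref{linearization} and \eqref{picard} now show that $a|_{J[r]}=\beta$ and that $\widehat ac$ kills $J[r^2]$. As $a$ is injective on $J[r]$, it is an isogeny of degree prime to $r$, and so is $\widehat a$. Hence $c$ kills $J[r^2]$, which means that $c\in r^2\Hom(J,\widehat A)$.

By Theorem~\ref{standard} and Lemma~\ref{heisenberg}, the normalizer of $H$ in $\Aut(N)$ is in all cases an extension of $\Gamma$ by $H$. The isomorphism criterion is therefore Lemma~\ref{quotient}(3). Finiteness is part of Corollary~\ref{general}.
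\end{proof}

\begin{proof}[Proof of the equivalences in Theorem~\ref{torelli}]
Pullback, duality and tensoring by a line bundle give $(3)\Rightarrow(2)$, and $(2)\Rightarrow(1)$ is clear. Assume (1), and let $J'$ be the Jacobian of $C'$. By Theorem~\ref{main}, $U_{C'}(r',d')\simeq X_{A,\beta}$ with $\dim A=g$. Lemma~\ref{quotient}(3) gives
\[
 J'\simeq A,\qquad J'[r']\simeq J[r],\qquad SU_{C'}(r',L')\simeq N,
\]
where $\deg L'=d'$. So $C'$ has genus $g$, and $r'=r$. By Theorem~\ref{standard} the last isomorphism is standard, which gives (3).
\end{proof}

The exceptional case is treated in Examples~\ref{exone} and~\ref{extwo}.

\subsection{Real multiplication}

Suppose that $\End(J)=\fo$ is the ring of integers of a totally real field. The Rosati involution is then trivial. Write $J=\C^g/\Omega$, and for a fractional ideal $\fa$ put $J_\fa=\C^g/\fa\Omega$. Then $\Hom(J_\fa,J_{\mathfrak b})=\mathfrak b\fa^{-1}$. The Riemann form of $\lambda$ identifies $\widehat{J_\fa}$ with $J_{\fa^{-1}}$, and multiplication by a field element is its own dual. So the isometries $J\times\widehat J\to J_\fa\times\widehat{J_\fa}$ are the matrices with
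\[
 a,b\in\fa,\qquad c,e\in\fa^{-1},\qquad ae-bc=1.
\]

\begin{lemma}\label{pairs}
Up to isomorphism, the pairs $(A,\beta)$ satisfying \eqref{criterion} are the pairs $(J_\fa,a|_{J[r]})$, where $a\in\fa$ generates $\fa/r\fa$.
\end{lemma}
\begin{proof}
If \eqref{criterion} holds, then $A$ is a direct factor of $J^2$ of dimension $g$. It is the image of an idempotent of rank one in $M_2(\fo)$. The image of this idempotent in $\fo^2$ is isomorphic to an ideal $\fa$, so $A\simeq J_\fa$. The block $a\in\fa$ is bijective on $r$-torsion, so it generates $\fa/r\fa$.

Conversely, let $a$ generate $\fa/r\fa$. Then the integral ideal $a\fa^{-1}$ is prime to $r$. By the Chinese remainder theorem there is $c\in r^2\fa^{-1}$ such that $c\fa$ is prime to $a\fa^{-1}$. The equality $a\fa^{-1}+c\fa=\fo$ provides $e\in\fa^{-1}$ and $b\in\fa$ with $ae-bc=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rayclass}]
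The group $\Gamma$ acts on $J[r]$ through roots of unity in $\fo$, hence through $\{\pm1\}$. By Theorem~\ref{main} and Lemma~\ref{pairs}, $\FM(M)$ is the set of isomorphism classes of invertible $\fo$-modules equipped with a generator modulo $r$. This is the ray class group of modulus $r\fo$, an extension of $\operatorname{Cl}(\fo)$ by $(\fo/r\fo)^\times/\operatorname{im}\fo^\times$.
\end{proof}

\subsection{Counterexamples in the exceptional case}

Let $\fo$ be the ring of integers of a real quadratic field. A very general point of the corresponding Hilbert modular surface gives a principally polarized abelian surface $J$ with $\End(J)=\fo$. This surface is simple, and any simple principally polarized abelian surface is the Jacobian of a smooth curve. Let $C$ be the curve with Jacobian $(J,\lambda)$. If $C'$ is a curve of genus two with Jacobian $J'$, and $\beta:J[2]\to J'[2]$ is an isomorphism preserving the Weil pairings, then Lemma~\ref{heisenberg} gives
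\begin{equation}\label{symplectic}
 X_{J',\beta}\simeq U_{C'}(2,0).
\end{equation}

\begin{example}[Derived equivalent, but not isomorphic]\label{exone}
Take the field $\Q(\sqrt{65})$, and let $\fa$ be the ideal with $\fa^2=5\fo$. It is not principal, since $x^2-65y^2=\pm20$ has no solution modulo $13$. One fifth of the Riemann form of $\lambda$ is unimodular on $\fa\Omega$. So it makes $J'=J_\fa$ the Jacobian of a curve $C'$. The element $5\in\fa$ generates $\fa/2\fa$, and the corresponding isogeny $J\to J'$ pulls the polarization back to $5\lambda$. Its restriction $\beta$ to $J[2]$ thus preserves the Weil pairings. By Lemma~\ref{pairs}, Theorem~\ref{main} and \eqref{symplectic},
\[
 \Db(U_C(2,0))\simeq\Db(U_{C'}(2,0)).
\]
The two moduli spaces are not isomorphic, because their Albanese varieties $J$ and $J_\fa$ are not.
\end{example}

\begin{example}[Isomorphic moduli spaces on different curves]\label{extwo}
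Take $\fo=\Z[\sqrt6]$ and the totally positive unit $\varepsilon=5+2\sqrt6$. Let $C'$ be the curve with Jacobian $(J,\lambda\varepsilon)$. Since $\varepsilon\equiv1\pmod2$, the two polarizations give the same Weil pairing on $J[2]$. So $U_C(2,0)\simeq U_{C'}(2,0)$ by \eqref{symplectic}. An isomorphism $C\simeq C'$ would give a unit $u\in\fo$ with $u^2=\varepsilon$. There is none, since $\sqrt\varepsilon=\sqrt2+\sqrt3$.
\end{example}

This completes the proof of Theorem~\ref{torelli}.

\section{Autoequivalence groups}\label{secauto}

\subsection{The exact sequence}

\begin{proof}[Proof of Theorem~\ref{group}]
\emph{Lifts.}
Call
\[
 \widetilde\Phi=(f_*M_{\Theta_N^m})\bo F
\]
a \emph{lift} of $\Phi\in\Aut\Db(M)$ if $\pi^*\Phi\simeq\widetilde\Phi\pi^*$. Here $f\in\Aut(N)$ normalizes $H$, $m\in\Z$, and $F\in\Aut\Db(J)$. By Theorem~\ref{structure}, $\Phi$ is a descent $\Db(M)\to\Db(X_{A',\beta'})$ followed by an isomorphism $X_{A',\beta'}\to M$. By Lemma~\ref{quotient}(3) this isomorphism is induced by a product map, so a lift exists.

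As in \eqref{summands}, the pullback of the kernel of $\Phi$ is the direct sum of the simple kernels of the functors $\widetilde\Phi\,\eta_*$, for $\eta\in H$. By the Krull--Schmidt theorem, the lift is unique up to a deck transformation. Its kernel determines $f$, $m$ and $F$. Let $s\in\Gamma$ be the class of $f$ modulo $H$. Since $f^*\Theta_N\simeq\Theta_N$, we obtain a homomorphism
\begin{equation}\label{invariants}
 \Aut\Db(M)\longrightarrow\Z\times\Gamma\times U(J\times\widehat J),\qquad\Phi\longmapsto(m,s,\gamma(F)).
\end{equation}

\medskip\noindent
\emph{The kernel.}
The functor $S_{x,\xi}[j]$ has the lift $\id\bo T_xM_{r\xi}[j]$. These functors form a subgroup $\Z\times J(\C)\times\widehat J(\C)$ of the kernel of \eqref{invariants}. Conversely, let $\Phi$ lie in the kernel. It has a lift with $f=\id$ and $F=T_xM_\xi[j]$. Since $\widehat J$ is divisible, we may compose with an element of this subgroup and assume that $\pi^*\Phi\simeq\pi^*$. Applying $\pi_*$ shows that the kernel of $\Phi$ is a summand of $\bigoplus_{\xi\in\Xi}\Delta_*\delta^*P_\xi$. So $\Phi=S_{0,\xi}$ for some $\xi\in\Xi$.

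\medskip\noindent
\emph{The image.}
We claim that $(m,s,\smat abce)$ lies in the image of \eqref{invariants} if and only if
\begin{equation}\label{image}
 a|_{J[r]}=s,\qquad c|_{J[r]}=0,\qquad\widehat ac\equiv\frac{mr^2}{n}\pmod{r^2\End(J)}.
\end{equation}
For necessity, apply Proposition~\ref{linearization} and \eqref{picard} to the descent $\Db(M)\to\Db(X_{A',\beta'})$. The subsequent isomorphism has abelian part $u:A'\to J$ with $u\beta'=s$. It changes the first column $(a,c)$ to $(ua,\widehat u^{-1}c)$, and this leaves $\widehat ac$ unchanged. For sufficiency, choose $F$ with the given isometry. By \eqref{image}, $M_{\Theta_N^m}\bo F$ descends to an equivalence $\Db(M)\to\Db(X_{J,s})$. If $f$ represents $s$, then $f\times\id$ induces an isomorphism $X_{J,s}\to M$. The composite has the required image.

It remains to change coordinates. Put $\mathsf d=\operatorname{diag}(1,r)$ and
\[
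 v=\mathsf d^{-1}\gamma(F)\,\mathsf d=\mat{a}{rb}{c/r}{e}.
\]
Conjugation by $\mathsf d$ is a bijection from the isometries whose lower left block is divisible by $r$ to those whose upper right block is. Since $s$ preserves the Weil pairing, $a|_{J[r]}=s$ implies $\widehat a|_{J[r]}=s^{-1}$. The identity $\widehat ae-\widehat cb=1$ then gives $e|_{J[r]}=s$. The congruence in \eqref{image} becomes $(c/r)|_{J[r]}=(mr/n)s$. Thus \eqref{image} holds if and only if $(m,s,v)\in\mathcal U$, and we obtain \eqref{sequence}.

By Lemma~\ref{rouquier}, conjugation by $\Phi$ acts on $J\times\widehat J$ by an automorphism $v'$. Comparing lifts gives $\mathsf dv'=\gamma(F)\mathsf d$, so $v'=v$.
\end{proof}

\subsection{Failure of splitting}

Let $U(r)\subset U(J\times\widehat J)$ be the subgroup acting trivially on the $r$-torsion. It embeds in $\mathcal U$ by $v\mapsto(0,1,v)$.

\begin{proposition}\label{nonsplit}
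Suppose that $\End(J)\otimes\Q$ contains, as a unital subalgebra, a totally real field other than $\Q$ which is fixed pointwise by the Rosati involution. Then the homomorphism $\Phi\mapsto v$ has no section over any subgroup of finite index in $U(r)$. In particular, \eqref{sequence} does not split over any subgroup of finite index in $\mathcal U$.
\end{proposition}
\begin{proof}
Put $U=U(J\times\widehat J)$ and $\widetilde U=\Aut\Db(J)/(J\times\widehat J)$. By Orlov's results, $\widetilde U$ is a central extension of $U$ by the shifts. Taking the abelian factor of a lift defines a homomorphism $\Aut\Db(M)\to\widetilde U$. A section over $U_1\subset U(r)$ would therefore split $\widetilde U\to U$ over $\mathsf dU_1\mathsf d^{-1}$. If $U_1$ has finite index, this subgroup has finite index in $U$, because $\mathsf dU(r)\mathsf d^{-1}\supset U(r^2)$. Its preimage in $\widetilde U$ then has a homomorphism to $\Z$ sending $[1]$ to $1$. Composing with the transfer gives a homomorphism $\chi:\widetilde U\to\Z$. Since $[1]$ is central, $\chi([1])$ equals the index, so it is nonzero.

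Let $\Theta$ be a symmetric theta bundle on $J$ and $\mathcal F$ the Fourier transform. By \cite[Theorem~3.13]{Mukai}, the relations $\mathcal F^2=[-g]$ and $(M_\Theta\mathcal F)^3=[-g]$ hold in $\widetilde U$ up to the involution $(-1_J)^*$, which $\chi$ kills. Hence
\[
 \chi(M_\Theta)=\frac g6\,\chi([1])\neq0.
\]
On the other hand, Dirichlet's unit theorem gives a unit $u\neq\pm1$ of $\End(J)$ in the given field. Choose an integer $k>0$ with $k(u^2-1)^{-1}\in\End(J)$, and a line bundle $D$ with $\phi_D=k\lambda(u^2-1)^{-1}$. Then $u^*D\otimes D^{-1}$ is algebraically equivalent to $\Theta^k$. Since $M_{u^*D}$ is conjugate to $M_D$, we get $k\chi(M_\Theta)=0$, a contradiction.
\end{proof}

\begin{remark}
The hypothesis holds for the curve of \cite[Example~4.5]{Zuo}, which has genus three and no automorphisms. So the splitting in \cite[Theorem~1.3]{Zuo} does not extend to arbitrary $\End(J)$, even under the other hypotheses of that theorem. We do not determine the extension class of \eqref{sequence} for every Jacobian.
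\end{remark}

\end{document}
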